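\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\gt}{\mathfrak{gt}}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\ti}{\tilde}

\begin{document}

\title[The radius of convergence in the Kashiwara-Vergne conjecture]
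{Riemann-Hilbert problems and the radius of convergence in the Kashiwara-Vergne conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Kashiwara-Vergne conjecture has a solution, valid for all Lie
algebras, whose coefficients are rational and whose radius of convergence is the
largest possible: $\pi$ for operators on a Hilbert space, and $p^{-1/(p-1)}$ at
every prime $p$.
\end{abstract}

\maketitle

\section{Introduction}

In 1978 Kashiwara and Vergne \cite{KV} asked for a decomposition of the
Campbell-Hausdorff series in terms of two convergent Lie series $A,B$, subject to
a trace identity. Such a decomposition implies Duflo's theorem and its extension
to invariant distributions. Solutions were found for solvable Lie algebras in
\cite{KV}, for $\mathfrak{sl}(2,\R)$ by Rouvi\`ere \cite{Ro}, and for quadratic
Lie algebras by Vergne \cite{Ve} and by Alekseev-Meinrenken \cite{AM1}. The
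solvable and quadratic solutions have rational coefficients, but they do not work
for all Lie algebras \cite{AHT,AP}.

The general case was proved by Alekseev-Meinrenken \cite{AM2}. Their solution
converges near the origin, and they left open whether its coefficients are
rational. Alekseev-Torossian \cite{AT} then obtained rational solutions from
Drinfeld associators, as formal series. Alekseev-Enriquez-Torossian \cite{AET}
made this construction explicit, and showed by majorant estimates that the
Knizhnik-Zamolodchikov associator yields another real solution converging near
the origin. Bounds on the denominators of rational associators were given by
Alekseev-Podkopaeva-\v{S}evera \cite{APS}. As far as we know, no solution for all
Lie algebras has been shown to be both rational and convergent, and the best
possible domain of convergence has not been determined.

In this note we settle both questions. The Campbell-Hausdorff series converges
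for Hilbert space operators with $\|X\|+\|Y\|<\pi$ (see \cite{BC,MN}, and
\cite{La} for the history), and in $p$-adic normed Lie algebras for
$\|X\|,\|Y\|<p^{-1/(p-1)}$ \cite[Ch.~II, \S8]{Bo}. We will construct one rational
solution of the Kashiwara-Vergne problem which converges on all of these domains,
and show that no solution has a larger radius (Theorem \ref{th:main}). The main
step is to invert the monodromy map of the Knizhnik-Zamolodchikov equation on the
whole ball $\|X\|+\|Y\|<\pi$. This is a Riemann-Hilbert problem, and on that ball
its Toeplitz operator has positive real part, up to a constant factor. At a prime
$p$ we use logarithms of Galois automorphisms instead. Since the equations are
linear, the local solutions can then be merged by weak approximation.

Several ideas are borrowed. Inversion of the monodromy map near the origin goes
back to Lappo-Danilevsky \cite{LD}, and the factorization of matrix functions
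with positive real part is classical \cite{CG}. The angle estimate in Lemma
\ref{lem:angle} is the one used for the Magnus series \cite{MN,La}, and the use
of Galois elements to control denominators is taken from \cite{APS}. To make the
same solution optimal at the primes we rely on the recent proof of the
Deligne-Drinfeld conjecture \cite{OAI,Wi}. The statement over $\R$, including
rationality, does not depend on it.

\section{Quantitative formulation of the Kashiwara-Vergne property}

Let $k$ be a field of characteristic zero. For a series $c\in k\lla x,y\rra$,
denote by $c_w$ the coefficient of a word $w$, and by $c^{(n)}$ the part of degree
$n$. Put $z=\log(e^xe^y)$. With the signs of \cite{AM1}, we call a pair of Lie
series $A,B$ over $k$ a \emph{universal solution} if
\begin{equation}\label{eq:1}
\log(e^ye^x)-x-y=(1-e^{-\ad_x})A+(e^{\ad_y}-1)B,
\end{equation}
and if for every finite-dimensional Lie algebra $\g$ over a field containing $k$,
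\begin{multline}\label{eq:2}
\tr(\ad_X\,\delta_XA+\ad_Y\,\delta_YB)\\
=-\frac12\tr\Big(\frac{\ad_X}{e^{\ad_X}-1}+\frac{\ad_Y}{e^{\ad_Y}-1}
-\frac{\ad_Z}{e^{\ad_Z}-1}-1\Big)
\end{multline}
as formal power series in $X,Y\in\g$. Here $Z=z(X,Y)$, and $\delta_X,\delta_Y$ are
the partial differentials. The solution is \emph{symmetric} if $A(x,y)=B(-y,-x)$.

Let $v$ be a place of $\Q$. Thus $v=\infty$ or $v=p$ is a prime, and $\Q_v$ is
$\R$ or $\Q_p$. For a homogeneous polynomial $c$ over $\Q_v$ (or over $\C$, if
$v=\infty$) let
$$
|c|_\infty=\sup_{\|X\|+\|Y\|\le1}\|c(X,Y)\|,\qquad |c|_p=\max_w|c_w|_p,
$$
where $X,Y$ range over bounded operators on complex Hilbert spaces. The
\emph{radius of convergence} of a series $c$ at $v$ is
$$
\rho_v(c)=\liminf_{n\to\infty}|c^{(n)}|_v^{-1/n}.
$$
Put $r_\infty=\pi$ and $r_p=p^{-1/(p-1)}$.

\begin{theorem}\label{th:main}
{\rm(a)} There is a symmetric universal solution $(A,B)$ with rational
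coefficients such that
$$
\rho_v(A)=\rho_v(B)=r_v\quad\text{for every place }v.
$$
{\rm(b)} Every universal solution over $\Q_v$ satisfies
$\min(\rho_v(A),\rho_v(B))\le r_v$.
\end{theorem}

The proof will also recover the known bound $\rho_v(z)\ge r_v$. For a given Lie
algebra, the theorem has the following meaning.

\begin{corollary}\label{cor:main}
Let $(A,B)$ be as in Theorem \ref{th:main}(a).
\begin{enumerate}
\item[(i)] For any real or complex Lie subalgebra
$\g\subset\mathfrak{gl}(n,\C)$, the series $A,B$ converge to analytic solutions
of \eqref{eq:1}, \eqref{eq:2} on the set of $X,Y\in\g$ with $\|X\|+\|Y\|<\pi$, in
the operator norm of any Hermitian product.
\item[(ii)] Let $\g$ be a Banach Lie algebra with
$\|[X,Y]\|\le\|X\|\,\|Y\|$. Over $\R$, the series converge for
$\|X\|^{2/3}+\|Y\|^{2/3}<\pi^{2/3}$. Over $\Q_p$, with an ultrametric norm, they
converge for $\|X\|,\|Y\|<r_p$.
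\end{enumerate}
\end{corollary}

\begin{proof}
(i) The series $A,B,z$ converge locally uniformly on this convex set. The
eigenvalues of $X,Y,Z$ have imaginary parts in $(-\pi,\pi)$; for $Z$ see Section
\ref{sec:toeplitz}. Hence $\ad_X,\ad_Y,\ad_Z$ have no eigenvalues in
$2\pi i\Z\setminus\{0\}$. So both sides of each equation are analytic, and they
agree near $0$.

(ii) By Dynkin's formula, a Lie polynomial $c$ of degree $n$ is
$\frac1n\sum_wc_w[w]$, with $[w]$ the iterated bracket. This gives the $p$-adic
statement. Over $\R$, let $s,t>0$ and $m=s^{2/3}+t^{2/3}$, and put
$s_1=s^{2/3}/m$, $t_1=t^{2/3}/m$. Evaluate $c$ on $s_1$ and $t_1$ times the two
creation operators of the full Fock space, and apply the result to the vacuum.
This gives $\sum_w|c_w|^2w(s_1,t_1)^2\le|c|_\infty^2$. By Cauchy-Schwarz,
$$
\sum_w|c_w|\,w(s,t)\le|c|_\infty\,(s^2/s_1^2+t^2/t_1^2)^{n/2}
=|c|_\infty\,m^{3n/2}.\qedhere
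$$
\end{proof}

By Ado's theorem, (i) applies to every finite-dimensional real Lie algebra. The
bound in (i) is sharp for every ratio $\|X\|:\|Y\|$, even for solutions that are
not universal (Proposition \ref{prop:sharp}).

\section{Associators}

We recall what we need from Drinfeld's theory \cite{Dr}, in the conventions of
\cite{AET}.

\subsection{Basic facts}
Let $M(k)$ be the set of associators
$\Phi(a,b)=1+\frac1{24}[a,b]+\cdots$ with coupling constant $1$. Let $GT(k)$ be
the Grothendieck-Teichm\"uller group, whose elements are pairs $(\lambda,f)$ with
$\lambda\in k^\times$ and $f$ a group-like series. Its Lie algebra $\gt(k)$
consists of pairs $(s,\psi)$, with $s\in k$ and $\psi(a,b)$ a Lie series without
linear terms. Put
$$
P_s(k)=\{\psi:\ (s,\psi)\in\gt(k)\},\qquad s=0,1 .
$$
Thus $P_1(k)$ is an affine space over the vector space $P_0(k)$. Let $\grt(k)$ be
the graded Grothendieck-Teichm\"uller Lie algebra, completed by degree. It is
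defined over $\Q$.

Write $c^-(a,b)=c(-a,-b)$, and call $c$ \emph{even} if $c^-=c$. Let $E$ be the
derivation multiplying each term by its degree. For $\sigma\in\grt(k)$ let
$D_\sigma$ be the derivation $a\mapsto[\sigma,a]$, $b\mapsto0$. Given
$\Phi\in M(k)$ and a series $c$, let $[c]_\Phi$ be the unique series $\psi$ with
$$
\psi(\Phi a\Phi^{-1},b)=c\,\Phi^{-1}.
$$
The following facts are proved in \cite[\S5]{Dr}.
\begin{enumerate}
\item[(D1)] $M(k)$ is stable under $\Phi\mapsto\Phi^-$, and there is an even
associator $\Phi_0\in M(\Q)$.
\item[(D2)] The map $\Phi\mapsto\psi_\Phi:=[E\Phi]_\Phi$ is a bijection
$M(k)\to P_1(k)$.
\item[(D3)] For $\Phi\in M(k)$, the map
$\sigma\mapsto\psi_{\Phi,\sigma}:=[D_\sigma\Phi+\Phi\sigma]_\Phi$ is a linear
isomorphism $\grt(k)\to P_0(k)$.
\end{enumerate}
Here (D3) is the infinitesimal form of the fact that $GT_1(k)$ and $GRT_1(k)$ act
simply transitively on $M(k)$. For homogeneous $\sigma$, the series
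$\psi_{\Phi,\sigma}$ is $\sigma$ plus terms of higher degree.

Clearly $(\psi_\Phi)^-=\psi_{\Phi^-}$ and
$(\psi_{\Phi,\sigma})^-=\psi_{\Phi^-,\sigma^-}$. Hence
$\psi\mapsto\frac12(\psi+\psi^-)$ projects $P_s(k)$ onto the subset $P_s^+(k)$ of
even elements, and $\psi_\Phi$ is even if and only if $\Phi$ is even. Choose a
homogeneous basis $\sigma_1,\sigma_2,\ldots$ of the even part of $\grt(\Q)$,
ordered by degree. Then $P_1^+(k)$ consists of the series
\begin{equation}\label{eq:coord}
\psi=\psi_{\Phi_0}+\sum_jc_j\,\psi_{\Phi_0,\sigma_j},\qquad c_j\in k,
\end{equation}
and the \emph{coordinates} $c_j$ are unique.

\subsection{Solutions attached to associators}
For $\Phi\in M(k)$ let $\mu=\mu_\Phi$ be the automorphism of $k\lla x,y\rra$ given
by
\begin{equation}\label{eq:mu}
\begin{aligned}
\mu(x)&=U_1xU_1^{-1},& U_1&=\Phi(x,-x-y),\\
\mu(y)&=U_2yU_2^{-1},& U_2&=e^{-(x+y)/2}\,\Phi(y,-x-y).
\end{aligned}
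\end{equation}

\begin{theorem}[Alekseev-Torossian, Alekseev-Enriquez-Torossian]\label{th:aet}
One has $\mu(z)=x+y$. Define Lie series $A_\Phi$ and $B_\Phi$, with no term
proportional to $x$ and to $y$ respectively, by
$$
\mu^{-1}E\mu(x)=x+[x,A_\Phi],\qquad \mu^{-1}E\mu(y)=y+[y,B_\Phi].
$$
If $\Phi$ is even, then $(A_\Phi,B_\Phi)$ is a universal solution.
\end{theorem}

See \cite[Theorem 2.1, Proposition 2.2 and \S2.3]{AET} and \cite{AT}; the signs of
$A,B$ there are opposite to ours. For general $\Phi$, the right side of
\eqref{eq:2} acquires extra terms from the odd part of $\log\Gamma_\Phi$. The
series $\Gamma_\Phi$ is determined by the fact that
$\Gamma_\Phi(a+b)/\Gamma_\Phi(a)\Gamma_\Phi(b)$ is the abelianization of
$1+b\,\partial_b\Phi$, so it is even when $\Phi$ is even.

Suppose $\psi=[c]_\Phi$. Applying $\mu$ to the left sides below and using
$\mu(z)=x+y$, we find
\begin{equation}\label{eq:transport}
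\begin{aligned}
\psi(x,-z)&=\mu^{-1}\big((c\,\Phi^{-1})(x,-x-y)\big),\\
\psi(y,-z)&=\mu^{-1}\big(e^{-(x+y)/2}\,(c\,\Phi^{-1})(y,-x-y)\,e^{(x+y)/2}\big).
\end{aligned}
\end{equation}
Note also that the substitution $(x,y)\mapsto(-y,-x)$ takes $z$ to $-z$. Hence it
acts by
\begin{equation}\label{eq:flip}
\psi(x,-z)\mapsto\psi^-(y,-z),\qquad \psi(y,-z)\mapsto\psi^-(x,-z).
\end{equation}

\begin{proposition}\label{prop:sol}
For every $\psi\in P_1^+(k)$, the series
$$
A=-\psi(x,-z)-\tfrac14(z-x),\qquad B=-\psi(y,-z)+\tfrac14(z-y)
$$
form a symmetric universal solution.
\end{proposition}

\begin{proof}
By (D2), $\psi=\psi_\Phi$ with $\Phi$ even. We have
$$
\mu^{-1}E\mu(x)=x+[\mu^{-1}((EU_1)U_1^{-1}),x],
$$
and similarly for $y$. So \eqref{eq:transport} with $c=E\Phi$ gives
$A_\Phi=-\psi(x,-z)$ and $B_\Phi=-\psi(y,-z)+\frac12(z-y)$. It remains to subtract
$\frac14(z-x,z-y)$. The pair $(z-x,z-y)$ solves the homogeneous forms of
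\eqref{eq:1} and \eqref{eq:2}, because $e^{-\ad_x}z=e^{\ad_y}z$, and because
$(\delta_XZ)\ad_X+(\delta_YZ)\ad_Y=\ad_Z$ has the same trace as $\ad_X+\ad_Y$.
Symmetry follows from \eqref{eq:flip}.
\end{proof}

Call a Lie series $\psi$ \emph{$v$-convergent} if both $\psi(x,-z)$ and
$\psi(y,-z)$ have radius of convergence at least $r_v$ at $v$. These series form
a vector space. By \eqref{eq:flip}, it is stable under $\psi\mapsto\psi^-$. Our
task is to find an element of $P_1^+(\Q)$ which is $v$-convergent for all $v$.

\section{A Riemann-Hilbert problem}

Let $\cH$ be a complex Hilbert space, $\cB$ its algebra of bounded operators, and
$S$ the strip $|\operatorname{Im}\lambda|<\pi$. Put
\begin{align*}
\Ball&=\{(X,Y)\in\cB^2:\ \|X\|+\|Y\|<\pi\},\\
\cN&=\{(\xi,\eta)\in\cB^2:\ \xi,\ \eta,\ \xi+\eta\text{ have spectrum in }S\}.
\end{align*}
The set $\cN$ is open, star-shaped, and invariant under simultaneous conjugation.

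\subsection{The monodromy map}
Let $a,b\in\cB$ have spectrum in $S$. Consider the equation
\begin{equation}\label{eq:kz}
\frac{dG}{dt}=\frac1{2\pi i}\Big(\frac at+\frac b{t-1}\Big)G
\end{equation}
on the plane cut along $(-\infty,0]$ and $[1,\infty)$. We look for a solution
$G_0=(\sum_{n}h_nt^n)\,t^{a/2\pi i}$ with $h_0=1$. This leads to the recursion
$$
\Big(n-\frac{\ad_a}{2\pi i}\Big)h_n=-\frac b{2\pi i}\sum_{j<n}h_j .
$$
The spectrum of $\ad_a$ consists of differences of points of $S$. So the operator
on the left is invertible for $n\ge1$, with inverse of norm $O(1/n)$ locally
uniformly in $a$. It follows that $h_n$ grows at most polynomially, and that
$G_0$ is holomorphic in $(t,a,b)$. It is invertible near $t=0$, hence everywhere.
In the same way we get an invertible solution $G_1$, equal to a holomorphic
function with value $1$ at $t=1$, times $(1-t)^{b/2\pi i}$. Then
$$
\Phi_\KZ(a,b)=G_1^{-1}G_0
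$$
is an invertible holomorphic function of $(a,b)$. Its Taylor series at the origin
is the Knizhnik-Zamolodchikov associator $\Phi_\KZ\in M(\C)$ \cite{Dr}.

Formulas \eqref{eq:mu} with $\Phi=\Phi_\KZ$ therefore define a holomorphic map
$$
F:\cN\to\cB^2,\qquad(\xi,\eta)\mapsto(X,Y),
$$
with Taylor series $(\mu_\KZ(x),\mu_\KZ(y))$, where $\mu_\KZ=\mu_{\Phi_\KZ}$. In
particular $F$ is biholomorphic near $0$. The operators $X,Y$ are similar to
$\xi,\eta$ respectively, and $e^Xe^Y=e^{\xi+\eta}$ by Theorem \ref{th:aet} and
analytic continuation.

From now on take $(a,b)=(\xi,-\xi-\eta)$ in \eqref{eq:kz}. The local forms of
$G_1$ and of $G_0=G_1\Phi_\KZ$ show that on the real axis
\begin{equation}\label{eq:jump}
G_1(t+i0)=G_1(t-i0)\,J(t),\qquad
J(t)=\begin{cases}e^X&t<0,\\ 1&0<t<1,\\ e^Xe^Y&t>1.\end{cases}
\end{equation}
Put $K(\xi,\eta)=G_1(i)$. This is an invertible holomorphic function on $\cN$,
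equivariant under conjugation. Define a holomorphic map $N:\cN\to\cN$ by
$N(\xi,\eta)=(K\xi K^{-1},K\eta K^{-1})$, where $K=K(\xi,\eta)$. By equivariance,
conjugating $(\xi,\eta)$ by $K^{-1}$ does not change the value of $K$. Hence
\begin{equation}\label{eq:N}
N(K^{-1}\xi K,\,K^{-1}\eta K)=(\xi,\eta).
\end{equation}

\subsection{Inversion by Toeplitz operators}\label{sec:toeplitz}
The radius $\pi$ enters through the following observation.

\begin{lemma}\label{lem:angle}
For $(X,Y)\in\Ball$ there exist an invertible $C\in\cB$ and $\delta>0$ such that
$$
\operatorname{Re}\langle Cgu,u\rangle\ge\delta\|u\|^2
\quad\text{for all }u\in\cH\text{ and }g\in\{1,e^X,e^Xe^Y\}.
$$
\end{lemma}

\begin{proof}
For $W\in\cB$ and $u\ne0$, the curve $s\mapsto e^{sW}u/\|e^{sW}u\|$ on the unit
sphere has speed at most $\|W\|$, and $\|e^Wu\|\ge e^{-\|W\|}\|u\|$. Hence, if
$h=e^{W_1}\cdots e^{W_m}$ with $\sum\|W_j\|\le\ell<\pi/2$, the real angle between
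$u$ and $hu$ is at most $\ell$, and
$$
\operatorname{Re}\langle hu,u\rangle\ge e^{-\ell}\cos\ell\ \|u\|^2 .
$$
Let $\ell=\frac12(\|X\|+\|Y\|)$. If $\ell=s\|X\|$ for some $s\in[0,1]$, take
$C=e^{-sX}$. Otherwise $\ell=\|X\|+s\|Y\|$ for some $s\in[0,1]$, and we take
$C=e^{-sY}e^{-X}$. In both cases the three operators $Cg$ have the form $h$
above.
\end{proof}

An operator whose real part is bounded below by a positive constant is
invertible. Applied to $C(e^Xe^Y+\lambda)$ with $\lambda\ge0$, this shows that the
spectrum of $e^Xe^Y$ avoids $(-\infty,0]$. So the principal logarithm $Z(X,Y)$ of
$e^Xe^Y$ is holomorphic on $\Ball$, has spectrum in $S$, and has Taylor series
$z$.

We pass to the coordinate $\zeta=(t+i)/(t-i)$. The lower half plane becomes the
unit disk, and the points $t=0,1,\infty,i$ go to $\zeta=-1,i,1,\infty$. For
$(X,Y)\in\Ball$, regard the function $J$ from \eqref{eq:jump} as a multiplication
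operator on $L^2(S^1,\cH)$. Let $Q$ be the orthogonal projection onto the
functions with only negative powers of $\zeta$ in their Fourier series, and
consider the Toeplitz operator
$$
T=QJQ\quad\text{on }QL^2(S^1,\cH).
$$
The constant operator $C$ commutes with $Q$. So Lemma \ref{lem:angle} gives
$\operatorname{Re}(CT)\ge\delta$, and $T$ is invertible. Identifying $u\in\cH$
with a constant function, define $\theta_n\in\cB$ by
\begin{equation}\label{eq:theta}
-T^{-1}Q(Ju)=\sum_{n\ge1}(\theta_nu)\,\zeta^{-n}.
\end{equation}
The $\theta_n$ are holomorphic functions of $(X,Y)\in\Ball$. Let
$\ti R:\Ball\to\cB^2$ be the holomorphic map whose components $\ti\xi,\ti\eta$
solve
\begin{equation}\label{eq:res}
\ti\eta-\ti\xi-i(\ti\xi+\ti\eta)=2\pi i\,\theta_1,\qquad
2(\ti\xi+\ti\eta)=2\pi i\,(2\theta_2-\theta_1^2).
\end{equation}

\begin{proposition}\label{prop:inverse}
The map $\ti R$ takes values in $\cN$. The holomorphic map
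$R=N\circ\ti R:\Ball\to\cN$ satisfies $R(0)=0$ and $F\circ R=\operatorname{id}$.
\end{proposition}

\begin{proof}
Suppose first that $(X,Y)=F(\xi,\eta)$ with $(\xi,\eta)$ small. Let
$\Theta=G_1^{-1}K$, viewed as a function of $\zeta$ off the unit circle. Then
$\Theta(\infty)=1$, and by \eqref{eq:jump} its boundary values satisfy
$\Theta_{\rm in}=J\,\Theta_{\rm out}$. Furthermore,
\begin{equation}\label{eq:ode}
-\Theta^{-1}\frac{d\Theta}{d\zeta}=\frac1{2\pi i}\,K^{-1}
\Big(\frac\xi{\zeta+1}+\frac\eta{\zeta-1}-\frac{\xi+\eta}{\zeta-i}\Big)K .
\end{equation}
The residues in \eqref{eq:ode} are small. By Gronwall's inequality,
$\|\Theta\|=O(|\zeta-\zeta_0|^{-1/4})$ near each singular point $\zeta_0$, on
either side of the circle. Hence for $u\in\cH$ both boundary values of $\Theta u$
are square integrable, and Cauchy's theorem gives $Q(\Theta_{\rm in}u)=0$ and
$\Theta_{\rm out}u=u+f$ with $f=Qf$. Thus $QJ(u+f)=0$, that is, $f=-T^{-1}Q(Ju)$.
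By \eqref{eq:theta},
$$
\Theta=1+\theta_1\zeta^{-1}+\theta_2\zeta^{-2}+\cdots\qquad(|\zeta|>1).
$$
Comparing the coefficients of $\zeta^{-2}$ and $\zeta^{-3}$ in \eqref{eq:ode}, we
find that $(K^{-1}\xi K,K^{-1}\eta K)$ solves \eqref{eq:res}. So this pair is
$\ti R(X,Y)$, and \eqref{eq:N} gives $N\ti R(X,Y)=(\xi,\eta)$. We have shown that
for $(X,Y)$ near $0$,
\begin{equation}\label{eq:local}
F(N\ti R(X,Y))=(X,Y),\qquad (N\ti R)_1(X,Y)+(N\ti R)_2(X,Y)=Z(X,Y).
\end{equation}

Now let $(X,Y)\in\Ball$ be arbitrary. The function
$(\ti\xi(s),\ti\eta(s))=\ti R(sX,sY)$ is holomorphic on a disk of radius greater
than $1$. Suppose there is a first $s_0\in(0,1]$ at which it lies outside $\cN$.
By analytic continuation, \eqref{eq:local} holds at $(sX,sY)$ for $0\le s<s_0$.
For these $s$, the operators $\ti\xi(s)$, $\ti\eta(s)$, $\ti\xi(s)+\ti\eta(s)$ are
therefore similar to $sX$, $sY$, $Z(sX,sY)$ respectively. By upper semicontinuity
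of the spectrum, there is $m<\pi$ such that the spectra of the last three
operators lie in $|\operatorname{Im}\lambda|\le m$ for all $s\in[0,1]$.

Let $c(s)$ be any of $\ti\xi(s)$, $\ti\eta(s)$, $\ti\xi(s)+\ti\eta(s)$. By
Vesentini's theorem \cite[\S6.4]{Ra}, the logarithm of the spectral radius of
$e^{\pm ic(s)}$ is a subharmonic function of $s$. It is at most $m$ on $[0,s_0)$.
A segment is non-thin at its end point \cite[\S3.8]{Ra}, which means that the
value of a subharmonic function there is its upper limit along the segment. So
the bound holds at $s_0$, and $c(s_0)$ has spectrum in $S$. This contradicts the
choice of $s_0$. (For matrices one can simply use continuity of the eigenvalues.)

Thus $\ti R(\Ball)\subset\cN$, and \eqref{eq:local} extends to all of $\Ball$.
\end{proof}

\begin{proposition}\label{prop:radius}
Suppose that $c\in\C\lla x,y\rra$ is, for every $\cH$, the Taylor series of a
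holomorphic function $\cN\to\cB$. Then $\rho_\infty(\mu_\KZ^{-1}(c))\ge\pi$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:inverse}, $d=\mu_\KZ^{-1}(c)$ is the Taylor series of the
holomorphic function $c\circ R$ on $\Ball$. Restricting to complex lines through
the origin, we see that $d^{(n)}(X,Y)\to0$ for every $(X,Y)\in\Ball$ and every
$\cH$.

Suppose $\rho_\infty(d)<\pi$. Then there are $r<\pi$ and, for infinitely many $n$,
pairs with $\|X_n\|+\|Y_n\|\le r$ and $\|d^{(n)}(X_n,Y_n)\|\ge1$. Pass to a
subsequence along which $\|X_n\|$ stays in an interval of length less than
$\pi-r$. The direct sum $(X,Y)$ of these pairs satisfies $\|X\|+\|Y\|<\pi$, and
$\|d^{(n)}(X,Y)\|\ge1$ for infinitely many $n$. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}

We first prove the following local statement, in Section \ref{sec:real} for
$v=\infty$ and in Section \ref{sec:padic} for $v=p$.

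\begin{proposition}\label{prop:local}
For every place $v$ we have $\rho_v(z)\ge r_v$, and there exist $v$-convergent
series
$$
\psi^v\in P_1^+(\Q_v),\qquad \psi_j^v\in P_0^+(\Q_v)\quad(j=1,2,\ldots),
$$
where $\psi^v_j$ is $\sigma_j$ plus terms of higher degree.
\end{proposition}

\subsection{The real place}\label{sec:real}
Proposition \ref{prop:radius} with $c=x+y$ gives $\rho_\infty(z)\ge\pi$. Let
$\Phi=\Phi_\KZ$. The series $E\Phi$ and $D_{\sigma_j}\Phi$ are the derivatives of
$\Phi$ along polynomial vector fields on $\cB^2$. Like $\Phi^{\pm1}$, they are thus
holomorphic on the set of pairs $(a,b)$ with spectra in $S$. By
\eqref{eq:transport} and Proposition \ref{prop:radius}, the series
$\psi_\Phi\in P_1(\C)$ and $\psi_{\Phi,\sigma_j}\in P_0(\C)$ are
$\infty$-convergent.

Complex conjugation of coefficients preserves $|\cdot|_\infty$, as one sees by
conjugating the matrix entries of $X,Y$ in an orthonormal basis. Hence the real
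parts of the even parts of these series are again $\infty$-convergent. They lie
in $P_1^+(\R)$ and $P_0^+(\R)$ by \eqref{eq:coord}, and we take them as
$\psi^\infty$ and $\psi_j^\infty$.

\subsection{The $p$-adic places}\label{sec:padic}
The action of $\operatorname{Gal}(\bar\Q/\Q)$ on the fundamental group of
$\mathbb{P}^1\setminus\{0,1,\infty\}$ defines a subgroup
$\mathcal{G}\subset GT(\Q_p)$; see \cite[\S4]{Dr} and \cite{Ih}. For
$(\lambda,f)\in\mathcal{G}$, the number $\lambda$ is a value of the cyclotomic
character, and $f$ lies in the free pro-$p$ group on $e^a,e^b$. We need two
facts.
\begin{enumerate}
\item[(G1)] Every $\lambda\in\Z_p^\times$ occurs.
\item[(G2)] The degree $n$ part of $\grt(\Q_p)$ is spanned by the components
$f^{(n)}$ of those $(1,f)\in\mathcal{G}$ for which $f-1$ has no terms of degree
less than $n$.
\end{enumerate}
The first is the surjectivity of the cyclotomic character. For the second, the
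components $f^{(n)}$ span a graded Lie subalgebra of $\grt(\Q_p)$ \cite{Ih}. By
Hain-Matsumoto \cite{HM} and Brown \cite{Br}, it is free on one generator in each
odd degree $\ge3$. By \cite{OAI} (see \cite[Theorem 1.1]{Wi}, and also
\cite{ES}), the dimension of $\grt$ in each degree is at most that of this free
Lie algebra. So the two coincide.

If $(\lambda,f)\in\mathcal{G}$ has $\lambda\in1+p^2\Z_p$, it has a logarithm
$(\log\lambda,\psi)\in\gt(\Q_p)$. This is defined in each finite-dimensional
quotient of $GT$, which is an extension of the multiplicative group by a unipotent
group.

\begin{lemma}\label{lem:padic}
The series $\psi$ is $p$-convergent, and $\rho_p(z)\ge r_p$.
\end{lemma}

\begin{proof}
Fix $0<r<r_p$. Let $\cA_r$ be the Banach algebra of series $c(a,b)$ over $\Q_p$
with $|c^{(n)}|_p\,r^n\to0$, normed by $\|c\|=\max_n|c^{(n)}|_p\,r^n$. Since
$|n!|_p\ge r_p^{n-1}$, the series $e^a-1$ and $\log(1+a)$ belong to $\cA_r$ and
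have norm $r$. Therefore $\cA_r$ and its norm have the same description in terms
of the generators $\hat a=e^a-1$ and $\hat b=e^b-1$. In particular
$\log(e^ae^b)=\log(1+\hat a+\hat b+\hat a\hat b)$ lies in $\cA_r$, with norm at
most $r$. This proves the claim about $z$.

The group $GT$ acts on series by the automorphisms
$$
\gamma:\quad a\mapsto\lambda faf^{-1},\qquad b\mapsto\lambda b .
$$
Modulo any given degree, $\log\gamma$ is the derivation attached to
$(\log\lambda,\psi)$, so that
\begin{equation}\label{eq:log}
(\log\gamma)(a)=(\log\lambda)\,a+[\psi,a].
\end{equation}
Let $\mathfrak{m}$ be the augmentation ideal of $\Z_p\lla\hat a,\hat b\rra$. Then
$f\in1+\mathfrak{m}$, and
$$
\gamma(\hat a)=f(1+\hat a)^\lambda f^{-1}-1,\qquad
\gamma(\hat b)=(1+\hat b)^\lambda-1 .
$$
Hence $\gamma(\hat a)-\hat a$ and $\gamma(\hat b)-\hat b$ belong to
$p\mathfrak{m}+\mathfrak{m}^2$. Their norms are at most $\epsilon r$, where
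$\epsilon=\max(1/p,r)<1$. By the ultrametric inequality,
$\|\gamma(w)-w\|\le\epsilon\|w\|$ for every word $w$ in $\hat a,\hat b$. So
$\gamma-1$ has operator norm at most $\epsilon$ on $\cA_r$, and the series for
$\log\gamma$ converges to a bounded operator. By \eqref{eq:log},
$[\psi,a]\in\cA_r$.

The coefficient of $wa$ in $[\psi,a]$ is $\psi_w$ if the word $w$ begins with $b$,
and $\psi_w-\psi_{w'a}$ if $w=aw'$. Powers of $a$ do not occur in $\psi$. By
induction on the number of initial letters $a$ in $w$, we obtain
$|\psi^{(n)}|_p\le|[\psi^{(n)},a]|_p$. Thus $\psi\in\cA_r$. Since $x,y,z$ have norm
at most $r$, the series $\psi(x,-z)$ and $\psi(y,-z)$ lie in $\cA_r$ as well. This
holds for every $r<r_p$.
\end{proof}

By (G1) we may take $\lambda=1+p^2$. Then $\psi/\log\lambda\in P_1(\Q_p)$, and we
let $\psi^p$ be its even part. For $(1,f)$ as in (G2), the series $\psi$ lies in
$P_0(\Q_p)$ and equals $f^{(n)}$ plus terms of higher degree. By (G2), a linear
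combination of such series has leading term $\sigma_j$, and we let $\psi_j^p$ be
its even part. This completes the proof of Proposition \ref{prop:local}.

\subsection{A rational solution}
For a Lie series $\psi$ over $\Q_v$ and $r>0$, put
$$
\nu_{v,r}(\psi)=\sum_n\big(|\psi(x,-z)^{(n)}|_v+|\psi(y,-z)^{(n)}|_v\big)\,r^n .
$$
Thus $\psi$ is $v$-convergent if and only if $\nu_{v,r}(\psi)<\infty$ for all
$r<r_v$.

For any scalars $t_j^v\in\Q_v$, the sum
\begin{equation}\label{eq:sum}
\psi^v+\sum_jt_j^v\,\psi_j^v
\end{equation}
is finite in each degree and belongs to $P_1^+(\Q_v)$. The difference
$\psi_j^v-\psi_{\Phi_0,\sigma_j}$ is an element of $P_0^+(\Q_v)$ whose terms have
degree greater than that of $\sigma_j$. Hence it involves only the
$\psi_{\Phi_0,\sigma_i}$ with $i>j$. It follows that the $j$-th coordinate
\eqref{eq:coord} of the series \eqref{eq:sum} has the form
$$
t_j^v+l_j^v(t_1^v,\ldots,t_{j-1}^v),
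$$
with $l_j^v$ an affine function.

Enumerate the places as $v_1,v_2,\ldots$. We choose $c_j\in\Q$ recursively, and
put $t_j^v=c_j-l_j^v(t_1^v,\ldots,t_{j-1}^v)$ for all $v$. Since $\Q$ is dense in
$\Q_{v_1}\times\cdots\times\Q_{v_j}$, we can choose $c_j$ such that
\begin{equation}\label{eq:small}
\nu_{v,r}(t_j^v\psi_j^v)\le2^{-j}\qquad
\text{for }v\in\{v_1,\ldots,v_j\},\quad r=(1-2^{-j})\,r_v .
\end{equation}
Let $\psi\in P_1^+(\Q)$ be the series with coordinates $c_j$. For each $v$ it is
equal to the sum \eqref{eq:sum}. Given $v$ and $r<r_v$, all terms of this sum
have finite $\nu_{v,r}$, and by \eqref{eq:small} the $j$-th term has
$\nu_{v,r}\le2^{-j}$ for large $j$. So $\psi$ is $v$-convergent for every $v$.

Proposition \ref{prop:sol} now gives a symmetric universal solution over $\Q$ with
$\rho_v(A),\rho_v(B)\ge r_v$ for all $v$. By symmetry, $\rho_v(A)=\rho_v(B)$.
Hence part (a) of Theorem \ref{th:main} will follow from part (b).

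\subsection{Optimality}
At the real place, the obstruction already appears for a quadratic Lie algebra.
Let $h=\operatorname{diag}(i,-i)\in\mathfrak{su}(2)$, so that $\|h\|=1$.

\begin{proposition}\label{prop:sharp}
Let $s,t\ge0$ with $s+t=\pi$. No analytic solution of \eqref{eq:1} near the origin
of $\mathfrak{su}(2)\times\mathfrak{su}(2)$ extends analytically to a neighborhood
of the segment from $0$ to $(sh,th)$.
\end{proposition}

\begin{proof}
Otherwise $W=X+Y+(1-e^{-\ad_X})A+(e^{\ad_Y}-1)B$ is analytic near the segment. By
analytic continuation, $e^W=e^Ye^X$ near the segment and $W=X+Y$ on it. At the
end point $W=\pi h$, where the differential of the exponential map has rank $1$.
But $(X,Y)\mapsto e^Ye^X$ has rank $3$ there, since one of $s,t$ is less than
$\pi$.
\end{proof}

This proves (b) for $v=\infty$. For $v=p$, write
$$
A=\kappa'x+\alpha(\ad_x)y+O(y^2),\qquad B=\kappa x+O(y),
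$$
and let $\varphi(t)=t/(e^t-1)=\sum_n\beta_nt^n/n!$. The part of \eqref{eq:1} that
is linear in $y$ reads $\varphi(t)-1=(1-e^{-t})\alpha(t)-\kappa t$. Therefore
$$
\alpha(t)=-\varphi'(t)-1+\kappa\,(\varphi(t)+t).
$$
For odd $n\ge3$, the coefficient of $x^ny$ in $A$ is thus $-\beta_{n+1}/n!$. If
moreover $p-1$ divides $n+1$, then $|\beta_{n+1}|_p=p$ by the von Staudt-Clausen
theorem. Since $|n!|_p^{1/n}\to r_p$, we conclude that $\rho_p(A)\le r_p$. The
proof of Theorem \ref{th:main} is complete.

\begin{remark}
The Deligne-Drinfeld conjecture was used only for (G2), that is, to obtain the
$\psi_j^p$. Without it, the same argument gives a rational solution of radius
$\pi$, and for each $p$ a solution over $\Q_p$ of radius $r_p$. The rational
solution is obtained by successive choices, and we have no closed formula for it.
\end{remark}

\begin{remark}
Corollary \ref{cor:main}(i) and Proposition \ref{prop:sharp} determine the largest
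domain of convergence that can be described by the operator norms of $X$ and $Y$.
For a given $\g$ one may ask for more: is there an analytic solution on the
largest star-shaped set to which $Z$ continues with $\ad_X,\ad_Y,\ad_Z$ having no
eigenvalues in $2\pi i\Z\setminus\{0\}$? We have not been able to decide this. Our
construction needs the invertibility of $T$, which we have proved only on $\Ball$.
\end{remark}

\end{document}
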